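\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Sharp bounds on the number of polynomial growth solutions\\ of uniformly elliptic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A solution of growth order $d$ is a weak solution of $\operatorname{div}(A\nabla u)=0$ on $\R^n$ such that $u(x)=O(|x|^d)$. For symmetric measurable $A$ with ellipticity ratio $K$, these solutions form a space of finite dimension $h_d(A)$. Li and Wang (2000) asked for the sharp constant in the bound $h_d(A)\le Cd^{n-1}$. We find it. For $n\ge3$ and $K>1$, the supremum of $h_d(A)$ over $A$ is asymptotic to $(\frac n{n-1})^{n-1}K^{(n-1)/2}$ times the Euclidean count as $d\to\infty$. We also determine this supremum for all $d>0$ and $K\ge1$, up to constants that depend only on $n$: it is of order $1+(\sqrt K/\log(1+1/d))^{n-1}$. The upper bounds compare Gram matrices at two scales. The sharp constant is attained by operators that permute spherical harmonics exactly.
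\end{abstract}

\section{Introduction}

Entire solutions of the equation
\begin{equation}\label{e:pde}
\operatorname{div}(A(x)\nabla u)=0,\quad x\in\R^n,\qquad I\le A(x)=A(x)^T\le KI,
\end{equation}
appear in regularity theory as blow-up limits, in homogenization as substitutes for polynomials, and in geometry as harmonic functions of metrics that are bi-Lipschitz to the Euclidean one. Let $h_d(A)$ be the dimension of the space of solutions that are $O(|x|^d)$. For the Laplacian,
\[
h_d(I)\sim c_nd^{n-1},\quad d\to\infty,\qquad c_n:=\frac2{(n-1)!}.
\]
For merely measurable $A$, the theory of De Giorgi, Nash and Moser gives $h_d(A)=1$ for small $d$. The Harnack inequality of Bombieri and Giusti (1972) shows that $d<e^{-C\sqrt K}$ suffices.

For larger $d$, finite dimensionality was first proved under structural hypotheses (Avellaneda and Lin (1989), Moser and Struwe (1992), Lin (1996)). The general bound $h_d(A)\le C(n,K)d^{n-1}$, $d\ge1$, comes from the work of Colding and Minicozzi (1997, 1998) and Li (1997). Li and Wang (2000) raised the problem of the sharp constant. In particular, they asked whether $h_d(A)\le C(n,K)\,c_nd^{n-1}$ holds with $C(n,K)\to1$ as $K\to1$. They proved the averaged estimate
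\begin{equation}\label{e:LW}
\sum_{i=1}^dh_i(A)\le K^{n-1}\frac{c_n}n\big(d^n+O(d^{n-1})\big).
\end{equation}

Two recent results concern the two ends of the range of $d$. OpenAI (2026a, 2026b) disproved Yau's dimension comparison for manifolds of nonnegative Ricci curvature. The second of these papers gives, for each $c<9/4$ and large $k$, metrics on $\R^3$ that are bi-Lipschitz close to the Euclidean one and carry at least $c(k+1)^2$ independent harmonic functions of growth $k$. So the question of Li and Wang has a negative answer for $n=3$. At the other end, Guerra (2026) constructed, for $n\ge3$ and large $K$, a nonconstant solution of growth order $e^{-c\sqrt K}$. These results leave open the sharp constant, its dependence on $K$, and the number of slowly growing solutions.

In this paper, we settle these three points. Write $h(n,K,d)$ for the supremum of $h_d(A)$ over all $A$ in \eqref{e:pde}. For $n\ge3$ and $K>1$, we prove that
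\begin{equation}\label{e:main1}
\lim_{d\to\infty}\frac{h(n,K,d)}{c_nd^{n-1}}=\Big(\frac n{n-1}\Big)^{n-1}K^{(n-1)/2}
\end{equation}
(Theorem \ref{t:constant}). In \eqref{e:LW}, the factor $K^{n-1}$ can be replaced with $K^{(n-1)/2}$, and with nothing smaller (Corollary \ref{c:upper}). Moreover, for $n\ge3$ and \emph{all} $K\ge1$ and $d>0$,
\begin{equation}\label{e:main2}
c\Big(\frac{\sqrt K}{\log(1+1/d)}\Big)^{n-1}\le h(n,K,d)\le1+C\Big(\frac{\sqrt K}{\log(1+1/d)}\Big)^{n-1},
\end{equation}
where $c$ and $C$ depend only on $n$ (Theorem \ref{t:all}). The Liouville theorem of Bombieri and Giusti, Guerra's example and the order $d^{n-1}$ are all instances of \eqref{e:main2}.

The argument has three parts.
\begin{itemize}
\item[$(S1)$] \textbf{Fast growth.} We bound from below the ratio of the determinants of the energy forms on two balls. The scheme is that of Li and Wang (2000). The optimal power of $K$ comes from splitting the energy into a flux and a tangential part, as Piccinini and Spagnolo (1972) did for one solution in the plane.
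\item[$(S2)$] \textbf{Exchange of modes.} We build operators under which each of many solutions visits many spherical harmonics in turn, and so grows at their mean rate. Passing a solution from one mode to another goes back to Pli\'s (1963) and Miller (1974). Here it is done exactly, for all the solutions at once, through a perturbation lemma in the spirit of Franks (1971). That the mean rate can be reached when $n=3$ and $K$ is near 1 is already contained in OpenAI (2026b).
\item[$(S3)$] \textbf{Slow growth.} We jointly diagonalize the $L^2$ forms of harmonic measure at two scales. This turns $N$ slow solutions into about $N$ disjoint regions that trap harmonic measure. A growth lemma with explicit dependence on $K$ limits how well a small region can trap. The link between dimension and disjoint sets is familiar from Grigor'yan (1990) and Li and Wang (1999). The matching examples use many potential wells where Guerra (2026) used two.
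\end{itemize}

Section \ref{s:prelim} fixes the notation. Section \ref{s:constant} presents the sharp constant, and Section \ref{s:all} the estimate for all growth orders. The proofs are in Appendices \ref{a:constant} and \ref{a:all}. Appendix \ref{a:useful} states the classical facts that they use.

\section{Preliminaries}\label{s:prelim}

We write $B_r$ for the open ball of radius $r$ about the origin, $S$ for the unit sphere, $\sigma$ for its surface measure, and $\kappa:=n-2$. The eigenvalues of $-\Delta_S$, with multiplicity, are $0=\mu_1<\mu_2\le\dots$. They are the numbers $\ell(\ell+\kappa)$, $\ell=0,1,\dots$, and
\begin{equation}\label{e:weyl}
\#\{k:\mu_k\le s^2\}\sim c_ns^{n-1},\quad s\to\infty.
\end{equation}
Unless stated otherwise, $c$ and $C$ are positive constants that depend only on $n$ and may differ between occurrences.

\subsection{Assumptions}

\noindent{\sc Assumption $(A1)$}: $A$ belongs to the class $\cA(K)$ of measurable, real symmetric matrix fields on $\R^n$ with $I\le A\le KI$.

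\medskip
\noindent{\sc Assumption $(A2)$}: solutions are real weak solutions in $H^1_{\rm loc}(\R^n)$, identified with their continuous representatives.

\medskip
For $d\ge0$, let $\cH_d(A)$ be the space of solutions that are $O(|x|^d)$ at infinity. Set
\[
h_d(A):=\dim\cH_d(A),\qquad h(n,K,d):=\sup_{A\in\cA(K)}h_d(A).
\]

\begin{remark}
Multiplying $A$ by a constant does not change the solutions. So $(A1)$ covers the bounds $\lambda I\le A\le\Lambda I$, with $K=\Lambda/\lambda$.
\end{remark}

\subsection{Polar coordinates}

Write $x=e^t\theta$ with $t\in\R$ and $\theta\in S$. We describe a coefficient field by the quadratic form $|x|^2A\nabla u\cdot\nabla u$ in the variables $(u_t,\nabla_\theta u)$. The energy is the integral of this form against $e^{\kappa t}\,dt\,d\sigma$. Condition $(A1)$ says that the form lies between $u_t^2+|\nabla_\theta u|^2$ and $K$ times that quantity. A point has zero capacity, so a function in $H^1_{\rm loc}(\R^n)$ that solves \eqref{e:pde} away from the origin is a solution.

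\begin{example}\label{ex:radial}
Let $A_{\rm rad}$ be given by the form $Ku_t^2+|\nabla_\theta u|^2$. If $\varphi$ is a spherical harmonic of degree $\ell$, and $\alpha\ge0$ satisfies $K\alpha(\alpha+\kappa)=\ell(\ell+\kappa)$, then $e^{\alpha t}\varphi(\theta)$ is a solution. Since $\alpha\le\ell/\sqrt K$, the dimension $h_d(A_{\rm rad})$ is at least the number of independent spherical harmonics of degree at most $\sqrt Kd$.
\end{example}

\section{The sharp constant}\label{s:constant}

\subsection{Energies at two scales (step $(S1)$)}

Let $V$ be an $N$-dimensional space of solutions that contains no nonzero constant. Define
\[
D_r(u,v):=\int_{B_r}A\nabla u\cdot\nabla v\,dx,\qquad u,v\in V.
\]
The kernels of these forms decrease with $r$ and have trivial intersection. Hence $D_r$ is positive definite for all $r\ge r_0$, for some $r_0>0$.

\begin{proposition}\label{p:det}
For $r_0\le r<R$,
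\[
\log\frac{\det D_R}{\det D_r}\ge\frac2{\sqrt K}\Big(\sum_{k=1}^N\sqrt{\mu_k}\Big)\log\frac Rr.
\]
Consequently, if $u_k\in\cH_{d_k}(A)$, $k=1,\dots,N$, are linearly independent modulo constants, then
\begin{equation}\label{e:sum}
\sum_{k=1}^N\Big(d_k+\frac\kappa2\Big)\ge\frac1{\sqrt K}\sum_{k=1}^N\sqrt{\mu_k}.
\end{equation}
\end{proposition}

\begin{corollary}\label{c:upper}
Let $n\ge2$ and $K\ge1$.
\begin{itemize}
\item[$(i)$] For every $d\ge0$, $h(n,K,d)\le C(\sqrt K(d+1))^{n-1}$.
\item[$(ii)$] $\displaystyle\limsup_{d\to\infty}\frac{h(n,K,d)}{c_nd^{n-1}}\le\Big(\frac n{n-1}\Big)^{n-1}K^{(n-1)/2}$.
\item[$(iii)$] For every $A\in\cA(K)$,
\[
\limsup_{d\to\infty}\frac1{d^n}\int_0^dh_s(A)\,ds\le\frac{c_n}nK^{(n-1)/2},
\]
with equality for $A=A_{\rm rad}$.
\end{itemize}
\end{corollary}

\subsection{Exchange of modes (step $(S2)$)}

The bound $(ii)$ exceeds the count in Example \ref{ex:radial} by the factor $(\frac n{n-1})^{n-1}$. The reason is that \eqref{e:sum} allows all $N$ solutions to grow at the mean of the first $N$ rates. The next result shows that this can happen.

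\begin{proposition}\label{p:lower}
Let $n\ge3$, $K>1$ and $\eta>0$. For every sufficiently large $d$, there is $A\in\cA(K)$ such that
\[
h_d(A)\ge(1-\eta)\Big(\frac n{n-1}\Big)^{n-1}K^{(n-1)/2}c_nd^{n-1}.
\]
\end{proposition}

\begin{theorem}\label{t:constant}
If $n\ge3$ and $K>1$, then \eqref{e:main1} holds. In the plane, $h(2,K,d)=2\lfloor\sqrt Kd\rfloor+1$ for all $K\ge1$ and $d\ge0$.
\end{theorem}

\begin{remark}
Read asymptotically in $d$, the question of Li and Wang therefore has a positive answer for $n=2$ and a negative answer for every $n\ge3$. In the latter case the sharp constant jumps from $1$ to $(\frac n{n-1})^{n-1}$ as soon as $K>1$. The planar formula is a short consequence of the Sto\"ilow factorization, and we include it only for completeness.
\end{remark}

\begin{remark}
The operator in Proposition \ref{p:lower} depends on $d$. We do not claim that a single operator attains \eqref{e:main1} along a sequence of orders. By Corollary \ref{c:upper}$(iii)$, a single operator always satisfies $\liminf_dh_d(A)/(c_nd^{n-1})\le K^{(n-1)/2}$.
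\end{remark}

\section{All growth orders (step $(S3)$)}\label{s:all}

Corollary \ref{c:upper}$(i)$ does not improve as $d\to0$. The gain in that range comes from the following growth lemma of Landis type.

\begin{lemma}\label{l:growth}
Let $n\ge3$ and $A\in\cA(K)$. Let $v\in H^1(B_2)\cap C(\overline{B_2})$ be a nonnegative supersolution. Suppose that
\[
|\{x\in B_2\setminus B_1:v(x)<1\}|\le m,\qquad0<m\le\sigma(S)/4.
\]
Then $v\ge\exp(-C\sqrt K\,m^{1/(n-1)})$ on $\overline{B_1}$.
\end{lemma}

\begin{theorem}\label{t:all}
Let $n\ge3$. The estimate \eqref{e:main2} holds for all $K\ge1$ and $d>0$.
\end{theorem}

\begin{example}
Let $K$ be large. The maximal number of independent solutions of linear growth is of order $K^{(n-1)/2}$. For $d=K^{-p}$, with $p>0$ fixed, it is of order $(\sqrt K/\log K)^{n-1}$. For $d=\exp(-K^\gamma)$, with $0<\gamma\le1/2$, it is of order $K^{(1/2-\gamma)(n-1)}$. In particular, only boundedly many independent solutions can grow as slowly as Guerra's.
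\end{example}

\appendix

\section{Proofs and auxiliary results: Section \ref{s:constant}}\label{a:constant}

\subsection{Upper bounds}

\noindent{\sc Proof of Proposition \ref{p:det}}: Let $\nu$ be a unit vector, and let $\xi_T$ be the part of $\xi\in\R^n$ orthogonal to $\nu$. Write $\xi=\xi'+c\nu$ with $c=(A\xi\cdot\nu)/(A\nu\cdot\nu)$. Then $A\xi'\cdot\nu=0$ and $|\xi'|\ge|\xi_T|$. Therefore
\begin{equation}\label{e:split}
A\xi\cdot\xi=A\xi'\cdot\xi'+\frac{(A\xi\cdot\nu)^2}{A\nu\cdot\nu}\ge|\xi_T|^2+\frac{(A\xi\cdot\nu)^2}K.
\end{equation}

The map $r\mapsto D_r$ is absolutely continuous. For almost every $r$, every $u\in V$ restricts to an element of $H^1(\partial B_r)$, and, with $\nu=x/|x|$,
\[
D_r'(u,u)=\int_{\partial B_r}A\nabla u\cdot\nabla u,\qquad D_r(u,u)=\int_{\partial B_r}u\,(A\nabla u\cdot\nu).
\]
The second identity follows by testing \eqref{e:pde} with $u$ times radial cutoffs.

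Fix such an $r\ge r_0$. Choose a $D_r$-orthonormal basis $v_1,\dots,v_N$ of $V$ in which $v_k$ is orthogonal, in $L^2(\partial B_r)$, to the first $k-1$ spherical eigenfunctions. This is possible by choosing $v_N,v_{N-1},\dots$ in that order. By \eqref{e:split},
\[
D_r'(v_k,v_k)\ge\int_{\partial B_r}\Big(\frac{\mu_k}{r^2}v_k^2+\frac{(A\nabla v_k\cdot\nu)^2}K\Big)\ge\frac2r\sqrt{\frac{\mu_k}K}\,D_r(v_k,v_k)=\frac2r\sqrt{\frac{\mu_k}K}.
\]
The sum of the left-hand sides is $(\log\det D_r)'$. Integration gives the first claim.

Caccioppoli's inequality gives $D_R(u_k,u_k)=O(R^{2d_k+\kappa})$. Hadamard's inequality bounds $\det D_R$ by the product of these diagonal entries. Letting $R\to\infty$ yields \eqref{e:sum}. $\Box$

\medskip
\noindent{\sc Proof of Corollary \ref{c:upper}}: For every finite $N\le h_d(A)-1$, \eqref{e:sum} gives
\[
\sqrt K\Big(d+\frac\kappa2\Big)\ge\frac1N\sum_{k\le N}\sqrt{\mu_k}.
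\]
By \eqref{e:weyl}, the right-hand side is at least $cN^{1/(n-1)}$ for $N\ge2$, and it is asymptotic to $\frac{n-1}n(N/c_n)^{1/(n-1)}$. This proves $(i)$ and $(ii)$.

For $(iii)$, let $d_k=\inf\{s:h_s(A)\ge k+1\}$, and let $N$ be the number of $d_k$ below $d$. Inequality \eqref{e:sum} holds with $d_k+\eta$ in place of $d_k$ for every $\eta>0$, and hence with $d_k$. So
\[
\int_0^d(h_s(A)-1)\,ds=\sum_{k\le N}(d-d_k)\le\sum_{k\ge1}\Big(d+\frac\kappa2-\sqrt{\frac{\mu_k}K}\Big)_+\sim\frac{c_n}nK^{(n-1)/2}d^n.
\]
Example \ref{ex:radial} gives the equality case. $\Box$

\subsection{The construction}

Let $n\ge3$ and $K>1$. Fix $\eps\in(0,1/3]$ so small that $K_0:=K(1-\eps)/(1+\eps)\ge1$, and fix a large integer $L$. In this subsection, $C$ may depend on $n$, $K$, $\eps$ and $L$.

\medskip
\noindent\textbf{The operators.} Let $\Sigma=\{s=(s_2,\dots,s_n):\sum|s_i|\le\eps\}$. A \emph{path} is a piecewise constant function $s:\R\to\Sigma$ that vanishes for $t\le0$. Let $X_{ab}=\theta_a\partial_b-\theta_b\partial_a$ be the rotation fields on $S$. They satisfy $\sum_{a<b\le n}(X_{ab}u)^2=|\nabla_\theta u|^2$. Hence, for any path and any measurable function $\rho(t,\theta)$ with $|\rho|\le\eps$, the form
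\[
\frac1{1-\eps}\Big(K_0(1+\rho)u_t^2+|\nabla_\theta u|^2+\sum_{i=2}^ns_i(t)\sum_{a<b\le i}(X_{ab}u)^2\Big)
\]
defines some $A\in\cA(K)$. With $\Delta_i=\sum_{a<b\le i}X_{ab}^2$, the equation is
\begin{equation}\label{e:cyl}
K_0\,\partial_t\big(e^{\kappa t}(1+\rho)u_t\big)=e^{\kappa t}T_{s(t)}u,\qquad T_s:=-\Delta_S-\sum_is_i\Delta_i.
\end{equation}

All the $T_s$ are diagonal in the basis $\{\varphi_j\}$ of Fact \ref{f:GT}. An index $j$ consists of a \emph{chain} $\ell_n\ge\dots\ge\ell_2\ge0$ and a \emph{parity} under $\theta_2\mapsto-\theta_2$. We call $\ell_n$ its degree. The eigenvalue of $T_s$ is
\[
\lambda_j(s)=\ell_n(\ell_n+\kappa)+\sum_is_i\,\ell_i(\ell_i+i-2),
\]
and it lies between $(1-\eps)\lambda_j(0)$ and $(1+\eps)\lambda_j(0)$.

For $j$ of positive degree, let $\alpha_j(s)$, $a_j$ and $\bar a_j$ be the positive roots $\alpha$ of $K_0\alpha(\alpha+\kappa)=\lambda$, for $\lambda=\lambda_j(s)$, $(1-\eps)\lambda_j(0)$ and $(1+\eps)\lambda_j(0)$, respectively. The root is a concave function of $\lambda$ that vanishes at $0$. Therefore $a_j\le\alpha_j(s)\le\bar a_j\le2a_j$.

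Let $J$ be the set of indices of degree $1,\dots,L$, and put $N=|J|$ and $\gamma=\max_J\bar a_j$. Let $J'\supset J$ be the set of indices of degree $1,\dots,L'$, where $L'$ is so large that $a_k\ge2\gamma+2$ for all $k$ of degree above $L'$. A matrix with rows and columns indexed by modes is called \emph{even} if its entries vanish whenever the two indices have different parities.

\medskip
\noindent\textbf{The unperturbed modes.} When $\rho=0$, the $j$th mode solves
\[
K_0(e^{\kappa t}y')'=e^{\kappa t}\lambda_j(s(t))\,y.
\]
The logarithmic derivative $v=y'/y$ satisfies $v'=\lambda_j/K_0-v(v+\kappa)$. For this equation, $[a_j,\bar a_j]$ is invariant forward in time and $[-\bar a_j-\kappa,-a_j-\kappa]$ is invariant backward. So there are positive solutions $y_j$ and $z_j$ whose logarithmic derivatives remain in the first and the second interval, respectively. We normalize them by $y_j=e^{\alpha_j(0)t}$ for $t\le0$ and by $e^{\kappa t}(y_j'z_j-y_jz_j')=1$. Then $e^{\kappa t}y_jz_j\le1/(2a_j+\kappa)$, which gives
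\begin{equation}\label{e:kernel}
\begin{aligned}
|y_j'(t)\,z_j'(t')|\,e^{\kappa t'}&\le2a_j\,e^{-a_j(t'-t)},&&t\le t',\\
|z_j'(t)\,y_j'(t')|\,e^{\kappa t'}&\le2a_j\,e^{-(a_j+\kappa)(t-t')},&&t'\le t.
\end{aligned}
\end{equation}

Two logarithmic derivatives satisfy $(v_1-v_2)'=-(v_1+v_2+\kappa)(v_1-v_2)$. Thus they approach each other at rate at least $1$: forward in time within the first interval, and backward within the second. In particular, for $j\in J$,
\begin{equation}\label{e:segment}
\log\frac{y_j(t+T)}{y_j(t)}=\alpha_j(s)T+O(1)\quad\text{if the path equals $s$ on }[t,t+T),
\end{equation}
where $O(1)$ is uniform in $T$ and in the path.

\medskip
\noindent\textbf{Windows.} Given $s^*\in\Sigma$ and $T_0\ge2$, a \emph{port} is a piece of path that equals $0$ on $[t_p-T_0,t_p)$ and $s^*$ on $[t_p,t_p+T_0)$. Its \emph{window} is $W_p=[t_p,t_p+1]$. The function $\rho$ will be supported in windows. For $k\in J'$ and $j\in J$, define on $W_p\times S$
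\[
\Theta_{kj}:=e^{\kappa t}\,z_k'(t)\,y_k(t_p)\,\frac{y_j'(t)}{y_j(t_p)}\,\varphi_j\varphi_k.
\]

\begin{lemma}\label{l:control}
One can choose $s^*$ and $T_0$ so that the following holds for every port of every path. There is a linear map $R_p$ from even $J'\times J$ matrices to functions on $W_p\times S$ that are even in $\theta_2$, such that
\[
\|R_pZ\|_\infty\le C\|Z\|,\qquad\int_{W_p\times S}(R_pZ)\,\Theta_{kj}\,dt\,d\sigma=Z_{kj},\quad k\in J',\ j\in J.
\]
\end{lemma}

\begin{proof}
Put $\omega_j(s)=\alpha_j(s)+\kappa/2=(\kappa^2/4+\lambda_j(s)/K_0)^{1/2}$. These functions are analytic on the convex set where $s_2,\dots,s_{n-1},1+s_n>0$. On a generic ray $(s_2,\dots,s_{n-1},1+s_n)=\tau v$, they take the form $(\kappa^2/4+\tau b_j)^{1/2}$, with distinct $b_j>0$ for distinct chains of $J'$. The Taylor coefficients at $\tau=0$ form a Vandermonde system. So the functions attached to distinct chains are linearly independent. Hence there is $s^*\in\Sigma$, with positive entries, for which the numbers $\omega_j:=\omega_j(s^*)$ attached to distinct chains of $J'$ are independent over $\mathbb Q$.

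Consider first the model case $T_0=\infty$, and put $\tau=t-t_p$. On the window,
\[
\frac{y_j(t)}{y_j(t_p)}=e^{-\kappa\tau/2}\big(c_je^{\omega_j\tau}+c_j'e^{-\omega_j\tau}\big),\qquad c_j+c_j'=1,\quad c_j-c_j'=\frac{\omega_j(0)}{\omega_j}\in(0,1),
\]
so that $c_j,c_j'>0$. Also, $z_k$ is a multiple of $e^{-(\kappa/2+\omega_k)\tau}$. Therefore
\[
\Theta_{kj}=\big(\beta_{kj}\,e^{(\omega_j-\omega_k)\tau}+\beta'_{kj}\,e^{-(\omega_j+\omega_k)\tau}\big)\varphi_j\varphi_k,\qquad\beta_{kj}\beta'_{kj}\ne0.
\]

We claim that the $\Theta_{kj}$ with $j,k$ of equal parity are linearly independent. Take a linear relation among them. If $j$ and $k$ have different chains, the exponent $\omega_j-\omega_k$ occurs only for that ordered pair of chains. At most two pairs of indices have those chains. Their angular factors are a common function, nonzero almost everywhere, times $\cos(m\vartheta)\cos(m'\vartheta)$ or $\sin(m\vartheta)\sin(m'\vartheta)$. These are independent, so the corresponding coefficients vanish. Only the terms with $k=j$ remain, and the same argument applies to them with the exponent $-2\omega_j$. This proves the claim.

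For finite $T_0$, the function $\Theta_{kj}$ is determined by the logarithmic derivatives of $y_j$, $y_k$ and $z_k$ on $W_p$. These differ from the model ones by $O(e^{-T_0})$, uniformly in the path. So for large $T_0$, the Gram matrix of the $\Theta_{kj}$ of equal parity has a uniformly bounded inverse. Define $R_p$ by the dual basis in their span. These functions are even in $\theta_2$, so the integrals for indices of different parity vanish.
\end{proof}

The next lemma shows that small prescribed changes of the transfer matrices can be realized exactly. Write $Y(t)=\operatorname{diag}(y_j(t))_{j\in J}$.

\begin{lemma}\label{l:realize}
There is $\delta\in(0,1/2]$, independent of the path, with the following property. Let a path have disjoint ports in $[0,\infty)$ at times $t_0<t_1<\dots$, with $\sup_p(t_{p+1}-t_p)<\infty$. Let $E_p$ be even $J\times J$ matrices with $\|E_p\|\le\delta$, and define
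\[
M_0=I,\qquad M_{p+1}=Y(t_{p+1})\,Y(t_p)^{-1}(I+E_p)\,M_p.
\]
If $\|M_p\|=O(e^{dt_p})$ for some $d>0$, then $h(n,K,d)\ge N$.
\end{lemma}

\begin{proof}
The ports are at least $2$ apart, and $1\le y_j(t')/y_j(t)\le e^{\gamma(t'-t)}$ for $t\le t'$ and $j\in J$. Hence
\begin{equation}\label{e:transfer}
\|M_qM_p^{-1}\|\le e^{(\gamma+1/2)(t_q-t_p)}\quad(q>p),\qquad\|M_qM_p^{-1}\|\le e^{(t_p-t_q)/2}\quad(q<p).
\end{equation}

\emph{Step 1: the equation with a source.} Let $\mathcal X$ be the Banach space of bounded sequences $g=(g_p)$, where $g_p$ is a row vector of $N$ functions in $L^2(W_p\times S)$ whose $j$th entry has the parity of $\varphi_j$. Given $g$, let $G=g_pM_p$ on $W_p$ and $G=0$ elsewhere. Write $G_k=\int_SG\varphi_k\,d\sigma$. We solve
\begin{equation}\label{e:source}
K_0\,\partial_t\big(e^{\kappa t}(U_t+G)\big)=e^{\kappa t}T_{s(t)}U
\end{equation}
for a row vector $U=\sum_kU_k\varphi_k$, mode by mode.

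For the constant mode, take $U_k=-\int_{-\infty}^tG_k$. For the other modes, variation of constants gives
\[
U_k=\xi_ky_k+\zeta_kz_k,\qquad U_k'+G_k=\xi_ky_k'+\zeta_kz_k',
\]
provided that $\xi_k'=e^{\kappa t}z_k'G_k$ and $\zeta_k'=-e^{\kappa t}y_k'G_k$. We fix the constants as follows. For every $k$, $\zeta_k=0$ before $t_0$. For $k\notin J'$, $\xi_k(t)=-\int_t^\infty e^{\kappa t'}z_k'G_k\,dt'$. For $k\in J'$, the row $y_k(t_0)\xi_k(t_0)$ is the $k$th row of $M_0$ if $k\in J$, and is zero otherwise.

Let $\cQ_p(g_p)$ be the even $J'\times J$ matrix whose $k$th row is
\[
y_k(t_p)\int_{W_p\times S}e^{\kappa t}z_k'\,g_p\,\varphi_k\,dt\,d\sigma.
\]
Then $\|\cQ_p\|\le C$. Extend $E_p$ and $M_p$ by zero rows on $J'\setminus J$, and suppose that
\begin{equation}\label{e:moment}
\cQ_p(g_p)=E_p\quad\text{for all }p.
\end{equation}
By induction, $y_k(t_p)\xi_k(t_p)$ is then the $k$th row of $M_p$, for every $k\in J'$ and every $p$. Consequently,
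\begin{equation}\label{e:Ut}
U_t=\big(f_p+(\cK g)_p\big)M_p\quad\text{on }W_p,\qquad f_p:=\Big(\frac{y_j'\varphi_j}{y_j(t_p)}\Big)_{j\in J}.
\end{equation}
Here the $k$th mode of $(\cK g)_pM_p$ is
\begin{itemize}
\item $-G_k$, for the constant mode;
\item $-G_k+\zeta_kz_k'+(\xi_k-\xi_k(t_p))y_k'$, for $k\in J'$;
\item $-G_k+\zeta_kz_k'+\xi_ky_k'$, for the remaining $k$.
\end{itemize}
These formulas define a linear operator $\cK$ on all of $\mathcal X$, whether or not \eqref{e:moment} holds.

\emph{Step 2: $\|\cK\|\le C$.} We estimate the effect of $g_q$ on $(\cK g)_p$ in each mode, using \eqref{e:kernel} and Young's inequality. Put $\Delta=|t_q-t_p|$.

If $q=p$, the kernels in \eqref{e:kernel} have bounded integrals, uniformly in $k$. The term $(\xi_k-\xi_k(t_p))y_k'$ involves only this window and the finitely many $k\in J'$, so it is bounded as well.

If $q>p$, only the modes with $a_k\ge2\gamma+2$ contribute. By \eqref{e:transfer} and $\Delta\ge2$, the norm is at most
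\[
2e^{-a_k(\Delta-1)}e^{(\gamma+1/2)\Delta}\le2e^{-\Delta/2}.
\]

If $q<p$, only $\zeta_k$ contributes. Since $\kappa\ge1$, the norm is at most $2e^{-(\Delta-1)}e^{\Delta/2}$.

These bounds are uniform in $k$ and summable in $q$. Parseval's identity gives $\|\cK\|\le C$. The same bounds show that the integrals defining $\xi_k$ converge.

\emph{Step 3: the fixed point.} Let $\rho=(\rho_p)$ be a sequence of functions on the sets $W_p\times S$, even in $\theta_2$, with $\|\rho\|_\infty$ small. The equation $w=\cK(\rho(f+w))$ has a unique solution $w(\rho)\in\mathcal X$, given by a Neumann series. It satisfies
\[
w(0)=0,\qquad\|w(\rho)-w(\tilde\rho)\|\le C\|\rho-\tilde\rho\|_\infty.
\]
The $(k,j)$ entry of $\cQ_p(\rho_pf_p)$ is $\int\rho_p\Theta_{kj}$. So, by Lemma \ref{l:control}, $g=\rho(f+w(\rho))$ satisfies \eqref{e:moment} whenever
\[
\rho_p=R_p\big(E_p-\cQ_p(\rho_p\,w_p(\rho))\big)\quad\text{for all }p.
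\]
The nonlinear term is quadratically small. Thus, for small $\delta$, the right-hand side is a contraction of a ball $\|\rho\|_\infty\le C\delta\le\eps$. Take its fixed point, and extend $\rho$ by zero outside the windows. By \eqref{e:Ut}, $G=\rho U_t$. Hence \eqref{e:source} is \eqref{e:cyl}.

\emph{Step 4: regularity and growth.} We have $a_ky_k\le y_k'$, $a_kz_k\le|z_k'|$ and $\lambda_k(0)\le Ca_k^2$. So the estimates of Step 2 control $\nabla_\theta U$ as well as $U_t$. Apply them on $[t_p,t_{p+1}]$, whose length is bounded, and add the constant mode. This gives
\[
\|U\|_{H^1([t_p,t_{p+1}]\times S)}=O\Big(\sum_{q\le p+1}\|M_q\|\Big)=O(e^{dt_p}).
\]
Before $t_0$, the series for $U$ contains only the $y_k$, with constant coefficients, and its $H^1$ norm on unit intervals decays exponentially as $t\to-\infty$. So the $N$ entries of $U$ belong to $H^1_{\rm loc}(\R^n)$ and solve \eqref{e:pde}. By local boundedness (Fact \ref{f:DG}), they lie in $\cH_d(A)$. They are independent, because before $t_0$ their modes in $J$ form the invertible matrix $Y(t)Y(t_0)^{-1}$.
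\end{proof}

\noindent{\sc Proof of Proposition \ref{p:lower}}: Along a path, the matrices $Y(t_p)^{-1}M_p$ are multiplied at the $p$th window by $I+Y(t_p)^{-1}E_pY(t_p)$. By the \emph{transfer} of a piece of path $[t,t']$ we mean $Y(t')\,\Pi\,Y(t)^{-1}$, where $\Pi$ is the ordered product of these factors over the windows in the piece. A matrix is \emph{monomial} if it has exactly one nonzero entry in each row and column.

\emph{Exchanging two modes.} Call $j,k\in J$ \emph{adjacent} if they have the same parity and there are $s^+,s^-\in\Sigma$ with $\lambda_j(s^+)>\lambda_k(s^+)$ and $\lambda_j(s^-)<\lambda_k(s^-)$. For such a pair, consider the following piece of path: a port, then $s^+$ for a time $T_1$, a second port, then $s^-$ for a time $T_1$, and a third port.

Let $r_1,r_2,r_3$ be the values of $y_j/y_k$ at the starting times of the three windows. By \eqref{e:segment}, we can fix $T_1$ so that $r_2\ge\delta^{-2}\max(r_1,r_3)$, whatever precedes the piece. Put $c=1/(\delta r_2)$, and let $e_{jk}$ denote the matrix units. At the three windows, take
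\[
E=cr_1\,e_{jk},\qquad E=-\frac1{cr_2}\,e_{kj},\qquad E=cr_3\,e_{jk}.
\]
These matrices are even and have norm at most $\delta$. The resulting product is
\[
\Pi=(I+ce_{jk})(I-c^{-1}e_{kj})(I+ce_{jk})=I-e_{jj}-e_{kk}+ce_{jk}-c^{-1}e_{kj}.
\]
So the transfer is monomial and its permutation is the transposition of $j$ and $k$. Its norm is at most $(1+\delta)^3e^{\gamma T'}$, where $T'$ is the length of the piece.

\emph{Connectedness.} Two indices of equal degree and parity differ in some $\ell_i$. They are adjacent, as one sees by taking $s_i=\pm\eps$ and the other entries zero. Next take $j$ with chain $(\ell,\ell,\dots,\ell)$ and $k$ with chain $(\ell+1,1,\dots,1)$, both of the same parity. Then $\lambda_j(0)<\lambda_k(0)$. For $s_2=\eps$ and the other entries zero,
\[
\lambda_j(s)-\lambda_k(s)=\eps(\ell^2-1)-(2\ell+1+\kappa).
\]
This is positive for $\ell\ge\ell_0=\ell_0(n,\eps)$.

Let $J^+$ and $J^-$ be the two parity classes of indices of degree $\ell_0,\dots,L$. Adjacency makes each of them a connected graph, so adjacent transpositions generate all of its permutations. Hence some finite concatenation of exchanges has a monomial transfer whose permutation $\pi$ is a single cycle on $J^+$, a single cycle on $J^-$, and the identity on the rest of $J$.

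\emph{Averaging.} Follow this concatenation with $s=0$ for a time $T$, and repeat the whole piece periodically. By \eqref{e:segment}, the transfer of each period is monomial, and the entry in its column $j$ has modulus at most
\[
\exp\big(\alpha_{\pi(j)}(0)\,T+C\big),
\]
where $C$ does not depend on $T$ or on the period.

Let $\bar\alpha$ be the larger of the two means of $\alpha_j(0)$ over $J^+$ and over $J^-$. The indices fixed by $\pi$ have $\alpha_j(0)\le\bar\alpha$. Every other column runs cyclically through its class. Therefore $\|M_p\|=O(e^{(\bar\alpha+C/T)t_p})$. Since $T$ is arbitrary, Lemma \ref{l:realize} gives $h(n,K,d)\ge N$ for every $d>\bar\alpha$.

Each parity class has $(1+o(1))\ell^{n-2}/(n-2)!$ indices of degree $\ell$, and these have $\alpha_j(0)\sim\ell/\sqrt{K_0}$. Thus, as $L\to\infty$,
\[
\bar\alpha\sim\frac{n-1}n\,\frac L{\sqrt{K_0}},\qquad N\sim c_nL^{n-1}.
\]
For large $d$, take $L=\lfloor(1-\eps)\frac n{n-1}\sqrt{K_0}\,d\rfloor$, so that $d>\bar\alpha$. As $\eps\to0$ we have $K_0\to K$, and the proposition follows. $\Box$

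\medskip
\noindent{\sc Proof of Theorem \ref{t:constant}}: For $n\ge3$, combine Corollary \ref{c:upper}$(ii)$ with Proposition \ref{p:lower}.

For $n=2$, Example \ref{ex:radial} gives the lower bound. Conversely, suppose that $h_d(A)\ge2k$ with $k\ge1$. For $u\in\cH_d(A)$ and $c\in\R$, let $F=u+i(v+c)$, where $v$ is the conjugate function of Fact \ref{f:plane}, normalized by $v(0)=0$. These maps form a real vector space of dimension at least $2k+1$. So some nonzero $F$ vanishes at $k$ given distinct points.

Write $F=P\circ f$ as in Fact \ref{f:plane}. Then $\operatorname{Re}P(w)=O(|w|^{\sqrt Kd})$, so $P$ is a polynomial of degree at most $\sqrt Kd$. It is nonzero and has $k$ distinct zeros. Hence $k\le\lfloor\sqrt Kd\rfloor$, which is the upper bound. $\Box$

\section{Proofs and auxiliary results: Section \ref{s:all}}\label{a:all}

The next proof combines Moser's logarithmic estimate with a level set iteration. The radial cutoffs vary only on well chosen spheres, a device also used by Bella and Sch\"affner (2021).

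\medskip
\noindent{\sc Proof of Lemma \ref{l:growth}}: By adding a positive constant to $v$ and then letting it tend to zero, we may assume that $v>0$ on $\overline{B_2}$. Put $w=-\log v$. Let $\eta$ be a Lipschitz function that vanishes on $\partial B_2$, and let $\ell\ge0$. Test the supersolution inequality with $\eta^2(v^{-1}-e^\ell)_+$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{e:log}
\int_{\{w>\ell\}}\eta^2A\nabla w\cdot\nabla w\le4\int_{\{w>\ell\}}A\nabla\eta\cdot\nabla\eta\le4K\int_{\{w>\ell\}}|\nabla\eta|^2.
\end{equation}

For $r\in[1,2]$, let $m(r,\ell)=\sigma\{\theta:w(r\theta)>\ell\}$. Put
\[
m_i=2m\cdot12^{-(n-1)i},\qquad g_i=\tfrac12\,6^{-i},\qquad i\ge0.
\]
We construct levels $0=\ell_0<\ell_1<\dots$ such that the set $\{r:m(r,\ell_i)\le m_i\}$ has measure at least $g_i$. For $i=0$, this follows from Markov's inequality.

Given $\ell_i$, choose three subsets $G^-,G^0,G^+$ of that set, ordered from left to right and each of measure $g_i/3$. Let $\eta$ be the radial function
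\[
\eta(r)=\frac3{g_i}\int_0^r(1_{G^-}-1_{G^+}).
\]
It vanishes at $r=2$ and equals $1$ on $G^0$. Put $f_r(\theta)=(w(r\theta)-\ell_i)_+$. By \eqref{e:log},
\[
\int_{G^0}\int_S|\nabla_\theta f_r|^2\,d\sigma\,dr\le\frac{CKm_i}{g_i}.
\]
So $\int_S|\nabla_\theta f_r|^2\le CKm_i/g_i^2$ for all $r$ in a subset of $G^0$ of measure at least $g_i/6=g_{i+1}$. For these $r$, the set $\{f_r\ne0\}$ has measure at most $m_i\le\sigma(S)/2$. Fact \ref{f:FK} and Chebyshev's inequality give
\[
m(r,\ell_i+\Delta)\le\frac{CK\,m_i^{1+2/(n-1)}}{g_i^2\,\Delta^2}.
\]
This is at most $m_{i+1}$ for $\Delta=C'\sqrt K\,m_i^{1/(n-1)}/g_i$, where $C'$ depends only on $n$. Set $\ell_{i+1}=\ell_i+\Delta$.

The increments equal $C\sqrt K\,m^{1/(n-1)}2^{-i}$. Hence $\ell_\infty:=\lim\ell_i\le C\sqrt K\,m^{1/(n-1)}$. There are radii $r_i\in[1,2]$ with $m(r_i,\ell_\infty)\to0$. Since $w$ is continuous, $m(\cdot,\ell_\infty)$ is lower semicontinuous, and so it vanishes at a limit point $r_*$ of the $r_i$. Thus $v\ge e^{-\ell_\infty}$ on $\partial B_{r_*}$. The minimum principle extends this bound to $\overline{B_1}$. $\Box$

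\medskip
\noindent{\sc Proof of Theorem \ref{t:all}}: Write $\Xi=\sqrt K/\log(1+1/d)$.

\medskip
\noindent\textbf{Upper bound.} Let $d_*=2016^{-2}$. If $d\ge d_*$, then $\Xi\ge\sqrt Kd\ge c\sqrt K(d+1)$, and Corollary \ref{c:upper}$(i)$ applies.

Let $d<d_*$ and $N=h_d(A)\ge2$. By Fact \ref{f:DG}, $\Xi\ge c$. So we may assume that $N$ exceeds any given constant that depends only on $n$.

\emph{Step 1: joint diagonalization.} With the notation of Fact \ref{f:measure}, write $\omega_R=\omega_R^0$. On $\cH_d(A)$, define
\[
Q_R(u,v):=\int_{\partial B_R}uv\,d\omega_R.
\]
If $Q_R(u,u)=0$, then $u=0$ on $B_R$. So $Q_R$ is positive definite for large $R$. By Jensen's inequality, $P_{2R}(u^2)\ge u^2$ in $B_{2R}$, and therefore
\[
Q_{2R}(u,u)-Q_R(u,u)=\int\big(P_{2R}(u^2)-u^2\big)\,d\omega_R\ge0.
\]
Since $\det Q_R=O(R^{2dN})$, there is a large $R$ with $\det Q_{2R}\le8^{dN}\det Q_R$.

Take a $Q_R$-orthonormal basis that diagonalizes $Q_{2R}$. The diagonal entries are at least $1$ and their product is at most $8^{dN}$. So $M\ge N/2$ of them are at most $64^d\le1+63d$. Let $\Phi:\R^n\to\R^M$ be the vector of the corresponding solutions. For $x\in\partial B_R$, put
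\[
g(x):=P_{2R}\big(|\Phi-\Phi(x)|^2\big)(x)=P_{2R}(|\Phi|^2)(x)-|\Phi(x)|^2.
\]
Then
\begin{equation}\label{e:iso}
\int\Phi\Phi^T\,d\omega_R=I,\qquad\int g\,d\omega_R\le63dM.
\end{equation}

\emph{Step 2: disjoint regions.} Let $\Gamma$ be the set of $x\in\partial B_R$ such that $\Phi(x)\ne0$ and $g(x)\le126d\,|\Phi(x)|^2$. Off $\Gamma$ we have $|\Phi|^2\le g/(126d)$. So \eqref{e:iso} gives $\int_\Gamma|\Phi|^2d\omega_R\ge M/2$.

Choose a maximal family $x_1,\dots,x_q\in\Gamma$ for which the unit vectors $e_i=\Phi(x_i)/|\Phi(x_i)|$ make pairwise angles of at least $\pi/4$. By maximality, $|\Phi|^2\le2\sum_i(\Phi\cdot e_i)^2$ on $\Gamma$. Integrating and using \eqref{e:iso}, we get $M/2\le2q$, so $q\ge N/8$.

The sets
\[
\Omega_i=\{y:|\Phi(y)-\Phi(x_i)|<|\Phi(x_i)|/4\}
\]
are pairwise disjoint, because $2\arcsin(1/4)<\pi/4$. Hence $|\Omega_i\cap B_{2R}|\le8|B_{2R}|/N$ for some $i$.

\emph{Step 3: the growth lemma.} For this $i$, let
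\[
v=\frac{16}{|\Phi(x_i)|^2}\,P_{2R}\big(|\Phi-\Phi(x_i)|^2\big).
\]
This is a nonnegative solution in $H^1(B_{2R})\cap C(\overline{B_{2R}})$. By Jensen's inequality, $v\ge1$ outside $\Omega_i$. Since $x_i\in\Gamma$, $v(x_i)\le2016d\le\sqrt d$. Rescale by $R$ and apply Lemma \ref{l:growth} with $m=8|B_2|/N$. We obtain
\[
\sqrt d\ge\exp\big(-C\sqrt K\,N^{-1/(n-1)}\big).
\]
Therefore $N\le C(\sqrt K/\log(1/d))^{n-1}\le C\,\Xi^{n-1}$.

\medskip
\noindent\textbf{Lower bound.} If $d\ge1/2$, then $\Xi\le3\sqrt Kd$, and Example \ref{ex:radial} suffices. Since $h(n,K,d)\ge1$, it remains to treat the case where $d<1/2$ and $\Xi$ exceeds a large constant that depends only on $n$. In particular, $K_1:=K/9\ge1$.

Let $b:S\to\R$ be Lipschitz with $|\nabla b|\le\sqrt{K_1}$. Consider the form
\[
3\big(K_1u_t^2+|\nabla_\theta u+u_t\nabla b|^2\big).
\]
It lies between $u_t^2+|\nabla_\theta u|^2$ and $9K_1$ times that quantity, so it defines some $A\in\cA(K)$. In the variable $\tau=t-b(\theta)$, the energy becomes
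\[
3\int\big(K_1u_\tau^2+|\nabla_\theta u|^2\big)\,e^{\kappa\tau}e^{\kappa b}\,d\tau\,d\sigma.
\]
Let $\psi$ be an eigenfunction of the form $\int|\nabla\psi|^2e^{\kappa b}d\sigma$ in $L^2(e^{\kappa b}d\sigma)$, with eigenvalue $K_1\alpha(\alpha+\kappa)$, $\alpha\ge0$. Then $e^{\alpha\tau}\psi(\theta)$ is a solution of growth order $\alpha$. Since $\kappa\ge1$, it follows that $h_d(A)$ is at least the number of eigenvalues that do not exceed $K_1d$.

Put $\delta=C_1\log(1/d)/\sqrt{K_1}$, where $C_1\ge1$ is chosen below in terms of $n$. Since $\Xi$ is large, $\delta\le1/4$. Choose $q\ge c\,\delta^{-(n-1)}$ points $\theta_i\in S$ whose geodesic balls of radius $4\delta$ are disjoint. Set
\[
b(\theta)=-\sqrt{K_1}\,\min_i\operatorname{dist}(\theta,\theta_i).
\]
Let $\psi_i$ equal $1$ within distance $2\delta$ of $\theta_i$, vanish beyond distance $3\delta$, and be linear in the distance in between. The weight $e^{\kappa b}$ is at least $e^{-\kappa\sqrt{K_1}\delta}$ within distance $\delta$ of $\theta_i$. It is at most $e^{-2\kappa\sqrt{K_1}\delta}$ where $\nabla\psi_i\ne0$. So the Rayleigh quotient of $\psi_i$ is at most
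\[
C\delta^{-2}e^{-\kappa\sqrt{K_1}\delta}\le\frac{CK_1\,d^{\kappa C_1}}{(C_1\log2)^2}\le K_1d,
\]
provided that $C_1$ is large. The $\psi_i$ have disjoint supports. By the min-max principle, $h_d(A)\ge q\ge c\,\Xi^{n-1}$. $\Box$

\section{Useful results}\label{a:useful}

\newtheorem{fact}[theorem]{Fact}

\begin{fact}[Moser (1961), Bombieri and Giusti (1972)]\label{f:DG}
Solutions are continuous and satisfy the strong maximum principle. The supremum of $|u|$ on a ball is at most $C(n,K)$ times the quadratic mean of $u$ on the doubled ball. Nonnegative solutions in $B_{2R}$ satisfy $\sup_{B_R}u\le e^{C\sqrt K}\inf_{B_R}u$. By iteration of the resulting decay of oscillation, $h_d(A)=1$ whenever $d<e^{-C'\sqrt K}$, where $C'$ depends only on $n$.
\end{fact}

\begin{fact}[Littman, Stampacchia and Weinberger (1963)]\label{f:measure}
Every $f\in C(\partial B_R)$ has a unique extension $P_Rf\in C(\overline{B_R})$ that solves \eqref{e:pde} in $B_R$. It is given by $P_Rf(x)=\int f\,d\omega_R^x$, where, for $x\in B_R$, $\omega_R^x$ is a probability measure with support $\partial B_R$. If $f$ is the restriction of a function in $H^1(B_R)\cap C(\overline{B_R})$, then $P_Rf\in H^1(B_R)$.
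\end{fact}

\begin{fact}[Dai and Xu (2013), Section 1.5]\label{f:GT}
The space $L^2(S)$ has a real orthonormal basis of spherical harmonics of the form $G_{\boldsymbol\ell}\cos(\ell_2\vartheta)$ and, when $\ell_2\ge1$, $G_{\boldsymbol\ell}\sin(\ell_2\vartheta)$. Here $\boldsymbol\ell=(\ell_n\ge\dots\ge\ell_2\ge0)$, $\vartheta$ is the polar angle in the $(\theta_1,\theta_2)$-plane, and $G_{\boldsymbol\ell}$ does not depend on $\vartheta$ and is nonzero almost everywhere. Both functions are eigenfunctions of $-\Delta_i$ with eigenvalue $\ell_i(\ell_i+i-2)$, for $i=2,\dots,n$.
\end{fact}

\begin{fact}[Faber--Krahn inequality]\label{f:FK}
Let $n\ge3$ and $f\in H^1(S)$. If $\sigma\{f\ne0\}\le m\le\sigma(S)/2$, then $\int_Sf^2\le Cm^{2/(n-1)}\int_S|\nabla f|^2$. This follows from the $L^1$ Sobolev inequality on $S$, applied to $f^2$, and H\"older's inequality.
\end{fact}

\begin{fact}[Astala, Iwaniec and Martin (2009), Chapters 3, 5 and 16]\label{f:plane}
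Let $n=2$, and let $u$ be a solution. Define its conjugate $v$, up to a constant, by taking $\nabla v$ to be the rotation of $K^{-1/2}A\nabla u$ through $\pi/2$. Then $u+iv=P\circ f$, where $P$ is entire and $f$ is a $\sqrt K$-quasiconformal homeomorphism of the plane. Moreover, $f^{-1}(w)=O(|w|^{\sqrt K})$ as $w\to\infty$.
\end{fact}

\section*{References}
\small
\setlength{\parindent}{0pt}
\setlength{\parskip}{3pt}

Astala, K., Iwaniec, T. and Martin, G. (2009), \emph{Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane}, Princeton University Press.

Avellaneda, M. and Lin, F.-H. (1989), Un th\'eor\`eme de Liouville pour des \'equations elliptiques \`a coefficients p\'eriodiques, \emph{C. R. Acad. Sci. Paris S\'er. I} 309, 245--250.

Bella, P. and Sch\"affner, M. (2021), Local boundedness and Harnack inequality for solutions of linear nonuniformly elliptic equations, \emph{Comm. Pure Appl. Math.} 74, 453--477.

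Bombieri, E. and Giusti, E. (1972), Harnack's inequality for elliptic differential equations on minimal surfaces, \emph{Invent. Math.} 15, 24--46.

Colding, T. H. and Minicozzi, W. P. (1997), Harmonic functions on manifolds, \emph{Ann. of Math.} 146, 725--747.

Colding, T. H. and Minicozzi, W. P. (1998), Weyl type bounds for harmonic functions, \emph{Invent. Math.} 131, 257--298.

Dai, F. and Xu, Y. (2013), \emph{Approximation Theory and Harmonic Analysis on Spheres and Balls}, Springer.

Franks, J. (1971), Necessary conditions for stability of diffeomorphisms, \emph{Trans. Amer. Math. Soc.} 158, 301--308.

Grigor'yan, A. (1990), Dimension of spaces of harmonic functions, \emph{Math. Notes} 48, 1114--1118.

Guerra, A. (2026), On the sharp H\"older exponent in the De Giorgi--Nash--Moser theory, arXiv:2606.28244.

Li, P. (1997), Harmonic sections of polynomial growth, \emph{Math. Res. Lett.} 4, 35--44.

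Li, P. and Wang, J. (1999), Counting massive sets and dimensions of harmonic functions, \emph{J. Differential Geom.} 53, 237--278.

Li, P. and Wang, J. (2000), Counting dimensions of $L$-harmonic functions, \emph{Ann. of Math.} 152, 645--658.

Lin, F.-H. (1996), Asymptotically conic elliptic operators and Liouville type theorems, in \emph{Geometric Analysis and the Calculus of Variations}, International Press, 217--238.

Littman, W., Stampacchia, G. and Weinberger, H. F. (1963), Regular points for elliptic equations with discontinuous coefficients, \emph{Ann. Scuola Norm. Sup. Pisa} 17, 43--77.

Miller, K. (1974), Nonunique continuation for uniformly parabolic and elliptic equations in self-adjoint divergence form with H\"older continuous coefficients, \emph{Arch. Rational Mech. Anal.} 54, 105--117.

Moser, J. (1961), On Harnack's theorem for elliptic differential equations, \emph{Comm. Pure Appl. Math.} 14, 577--591.

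Moser, J. and Struwe, M. (1992), On a Liouville-type theorem for linear and nonlinear elliptic differential equations on a torus, \emph{Bol. Soc. Brasil. Mat.} 23, 1--20.

OpenAI (2026a), A counterexample to integer-degree harmonic dimension comparison, preprint, \texttt{github.com/openai/math}.

OpenAI (2026b), A three-dimensional counterexample to integer-degree harmonic dimension comparison, preprint, \texttt{github.com/openai/math}.

Piccinini, L. C. and Spagnolo, S. (1972), On the H\"older continuity of solutions of second order elliptic equations in two variables, \emph{Ann. Scuola Norm. Sup. Pisa} 26, 391--402.

Pli\'s, A. (1963), On non-uniqueness in Cauchy problem for an elliptic second order differential equation, \emph{Bull. Acad. Polon. Sci.} 11, 95--100.

\end{document}
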